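# Caps, polarizations and the period mapping of a Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a closed oriented manifold of dimension at least three, every polarization of the real cohomology is the Hodge star of a Riemannian metric. The metric can be chosen to depend smoothly on the polarization. In particular, the period mapping of every closed oriented four-manifold is surjective, which settles the surjectivity conjecture appearing in work of Katz. The proof divides the manifold into caps and a complement in which forms carry arbitrarily little energy. The same method shows that the optimal stable systolic ratio of the quaternionic projective plane is 14.

## 1. Introduction

### 1.1. Overview

Let $M$ be a closed, connected, oriented smooth $n$-manifold. A Riemannian metric $g$ identifies $H^*(M;\mathbb R)$ with the harmonic forms, so that its Hodge star acts on cohomology. This operator satisfies the analogue of the Riemann bilinear relations. We call any operator satisfying these relations a polarization, and the assignment $g\mapsto *_g$ the period mapping.

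For $n=2$, describing the image is the Schottky problem. Our main result, Theorem 4.2, is that there are no further relations in any higher dimension:

> *If $n\ge3$, the period mapping is surjective and has a globally defined smooth right inverse.*

All degrees are prescribed at once, including the volume. For $n=4$ it follows that every maximal positive subspace of $H^2(M;\mathbb R)$ is the space of self-dual harmonic forms of some metric.

### 1.2. Caps and conservation of energy

The approach has an analogue in the scattering theory of E. Schippers and W. Staubach [SS]. They divide a compact Riemann surface into caps and their complement, and describe its polarization by the way that forms pass between the pieces. Unitarity of their scattering matrix yields the conservation law
$$\|\Upsilon v\|^2=\|v\|^2-\|\Theta v\|^2$$
for the generalized period map $\Upsilon$, where $\Theta v$ is the form induced on the complement [SS, Section 4.2]. Thus the influence of the complement is measured by the energy stored in it.

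Our construction runs in the inverse direction. In higher dimensions, closed forms can be carried through the complement at an arbitrarily small cost in energy. The contents of a cap can be rearranged, subject to conservation of the cup product. A conservation law (Proposition 2.3) then forces the polarization of $M$ to be close to the one built into the caps. By using many caps and changing only a small fraction of them at a time, we obtain continuous families, which can be corrected to exact solutions. The theorems of [SS] are specific to surfaces, so we prove what we need directly.

Several other ingredients have precedents. Networks of thin tubes were used by Y. Colin de Verdière [CdV] and by M. Camar-Eddine and P. Seppecher [CS], and [CdV] also passes from a degenerate model to an exact solution by perturbation. The use of pull-backs from lower-dimensional spaces, which cost no volume, goes back to I. Babenko [Ba].

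### 1.3. Periods and systolic inequalities

The period mapping of a four-manifold governs the occurrence of abelian instantons in gauge theory [DK, Section 4.3]. M. Katz [Ka] obtained estimates for conformal systoles conditional on its conjectured surjectivity. C. Scaduto [Sc] proved, by stretching along hypersurfaces, that the image is always dense and that the mapping is surjective when $b^+=1$. He obtained similar results in all dimensions divisible by four. To our knowledge these are the strongest earlier results, and the general case remained open. Corollary 4.3 settles it.

In dimension $4k+2$, the polarization in the middle degree defines a principally polarized abelian variety, the Lazzeri Jacobian studied by E. Rubei [Ru]. Corollary 4.4 solves its Schottky problem for $k\geq1$.

M. Gromov's stable systolic inequality for $\mathbb{CP}^2$ is sharp, with constant $2$ [Gr]. For $\mathbb{HP}^2$, V. Bangert, M. Katz, S. Shnider and S. Weinberger [BKSW] showed that the optimal constant lies in $[6,14]$. They also showed that it would equal $14$ if there were a manifold with holonomy $\mathrm{Spin}(7)$ and $b_4=1$. Theorem 5.1 gives the value $14$ unconditionally.### 1.4. Outline

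Section 2 collects facts about polarizations, energy and framed cycles. Section 3 shows how to rearrange the forms in a cap. Section 4 constructs the right inverse of the period mapping, and Section 5 treats systoles.

## 2. Preliminaries

### 2.1. About this section

Here we reduce the control of periods to a pointwise estimate on closed forms. Throughout the paper $M$ is closed, connected and oriented, of dimension $n\ge3$. We write
$$V^k=H^k(M;\mathbb R),\qquad V=\bigoplus_kV^k,\qquad b_k=\dim V^k,\qquad b=\dim V,$$
and $Q(x,y)=\int_Mx\wedge y$. A class or a linear functional is *rational* if it is defined over $H^*(M;\mathbb Q)$.

### 2.2. Polarizations

**Definition 2.1.** A *polarization* is a linear map $J:V\to V$ such that

1. $JV^k=V^{n-k}$, and $J^2=(-1)^{k(n-k)}$ on $V^k$;
2. $\langle x,y\rangle_J=Q(x,Jy)$ is an inner product.

The set of polarizations is denoted by $\mathcal P$. The *period* $\Pi(g)\in\mathcal P$ of a metric $g$ is the action of its Hodge star on harmonic forms.

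A polarization is an isometry of its inner product, and $Q(x,y)=\langle Jx,y\rangle_J$. We write $x^\flat=\langle x,\cdot\rangle_J$.

Let $\mathfrak p_J$ be the space of degree-preserving self-adjoint operators $S$ with $SJ=-JS$, with the Hilbert–Schmidt norm. If $J'\in\mathcal P$, then $G=J^{-1}J'$ is positive and satisfies $GJG=J$. It follows that $S\mapsto Je^S$ is a diffeomorphism $\mathfrak p_J\to\mathcal P$. Moreover, $e^{-S/2}$ conjugates $J$ to $Je^S$ and is an isometry between their inner products.

Define $S_J(g)\in\mathfrak p_J$ by $\Pi(g)=Je^{S_J(g)}$. If $h_gx$ denotes the harmonic representative of $x$, then
$$\|h_gx\|_g^2=\langle e^{S_J(g)}x,x\rangle_J. \tag{2.1}$$

### 2.3. Fields and the conservation law

**Definition 2.2.** A *field* on a manifold is a degree-preserving linear map $\omega$ from $V$, or from some of its summands, to smooth closed forms. A field on $M$ is *representing* if $[\omega x]=x$ for all $x$ in its domain.

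Given $J$ and $g$, choose a homogeneous $J$-orthonormal basis $(x_a)$ and set
$$|\omega|^2=\sum_a|\omega x_a|_g^2,\qquad \|\omega\|^2=\int_M|\omega|^2\,\mathrm{vol}_g .$$

**Proposition 2.3 (Conservation law).** *Every representing field $\omega$ defined on $V$ satisfies*
$$\tfrac12\|*\omega-\omega J\|^2=\|\omega\|^2-b\ \ge\ \|\omega-h_g\|^2+\tfrac12|S_J(g)|^2 .$$

*Proof.* Both $*$ and $J$ are isometries, and
$$(*\omega x_a,\omega Jx_a)_g=\int_M\omega x_a\wedge\omega Jx_a=Q(x_a,Jx_a)=1 .$$
This gives the equality. Exact forms are orthogonal to harmonic ones, so (2.1) gives $\|\omega\|^2=\|\omega-h_g\|^2+\operatorname{tr}e^S$, where $S=S_J(g)$. Since $S$ is conjugate to $-S$, we have $\operatorname{tr}e^S=\operatorname{tr}\cosh S\ge b+\frac12|S|^2$. ∎

### 2.4. Variation of the metric

Let $A$ be a bounded measurable $g$-symmetric endomorphism of $TM$, and put $g_A=g(e^A\cdot,\cdot)$. In an orthonormal frame diagonalizing $A$, with eigenvalues $a_i$, define an operator on forms by
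$$\hat A\,e^I=\Big(\tfrac12\sum_ia_i-\sum_{i\in I}a_i\Big)e^I .$$
Then
$$|\alpha|^2_{g_A}\mathrm{vol}_{g_A}=\langle e^{\hat A}\alpha,\alpha\rangle_g\,\mathrm{vol}_g. \tag{2.2}$$

**Lemma 2.4.** *The function $A\mapsto\|h_{g_A}x\|_{g_A}^2$ is smooth on $L^\infty$. Its derivative at $0$ is $A\mapsto(\hat Ah_gx,h_gx)_g$. For $\|A\|_\infty\le1$, its first two derivatives are bounded by $C_n\|h_gx\|_g^2$, where $C_n$ depends only on $n$.*

*Proof.* Let $E$ be the $g$-orthogonal projection onto the $L^2$ closure of the exact forms. Put $B=e^{\hat A}$ and $h=h_gx$. Minimizing the integral of (2.2) over the class $x$ gives
$$\|h_{g_A}x\|_{g_A}^2=(Bh,h)_g-\big((EBE)^{-1}EBh,\,EBh\big)_g ,$$
with the inverse taken on the range of $E$. Both $B$ and $B^{-1}$ are bounded in terms of $n$ and $\|A\|_\infty$, and $Eh=0$. All the claims follow. ∎

The inner products on a tangent space form a nonpositively curved symmetric space, with geodesics $t\mapsto g_{tA}$. By (2.2), the energy density of a fixed form is convex on this space. A finite weighted collection of inner products has a centre of mass, which depends smoothly on the data and satisfies Jensen's inequality for convex functions [Kr].

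### 2.5. Relaxed energy

Define a density $e_J(\omega)$ by taking, at each point, the infimum of $|\omega|^2\mathrm{vol}_g$ over all inner products on the tangent space. It is natural under diffeomorphisms and homogeneous of degree two in $\omega$.

**Lemma 2.5.** *The infimum of $\|\omega\|^2$ over smooth metrics equals $\int_Me_J(\omega)$. The corresponding statement holds for any nonnegative density depending continuously on the point and the inner product.*

*Proof.* Choose smooth metrics $g_1,g_2,\dots$ whose values are dense at every point, and let $f_j$ be the density of $g_j$. By dominated convergence, $\int\min_{j\le N}f_j$ tends to the integral of the pointwise infimum.

Fix $N$, and partition $M$ into Borel sets on each of which one $f_j$ is minimal. Approximate their indicator functions almost everywhere by smooth partitions of unity $(\psi_j)$. The densities of the metrics $\sum\psi_jg_j$ are uniformly bounded and converge almost everywhere to $\min_{j\le N}f_j$. ∎

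**Definition 2.6.** A field is *degenerate* at a point if some nonzero tangent vector there has zero contraction with all of its forms. It is *split in degree $k\le n/2$* at a point if
$$\omega=\lambda\otimes\alpha+\mu\otimes\beta+\omega' \tag{2.3}$$
there. Here $\lambda\in(V^k)^*$ and $\mu\in(V^{n-k})^*$, the term $\omega'$ involves only degrees less than $k$, and in some coframe
$$\alpha=f\,du_1\wedge\dots\wedge du_k,\qquad \beta=f'\,dv_1\wedge\dots\wedge dv_{n-k}.$$

Degeneracy is preserved by pull-back under any smooth map between $n$-manifolds.

**Lemma 2.7.** *The following hold at each point.*

1. *If $\omega$ is degenerate, then $e_J(\omega)=0$.*
2. *If $\omega$ vanishes in degrees greater than $n/2$, then $e_J(\omega)$ depends only on its part of degree $n/2$. In particular it is zero if that part is zero or absent.*
3. *If $\omega$ is split, then $e_J(\omega)\le2|\lambda|\,|\mu|\,|\alpha\wedge\beta|$.*

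*Proof.* For (1), shrink the metric in the direction of the given vector. For (2), shrink it conformally.

For (3) with $k>0$, use $g=s^{2/k}\sum du_i^2+t^{2/(n-k)}\sum dv_i^2$. The first two terms of (2.3) contribute the coefficient
$$|\lambda|^2f^2\,t/s+|\mu|^2f'^2\,s/t ,$$
whose infimum over $t/s$ is $2|\lambda||\mu||ff'|$. Now let $s\to0$ with $t/s$ fixed. A monomial of $\omega'$ with $i$ factors $du$ and $i'$ factors $dv$ contributes a multiple of $s^{2-2i/k-2i'/(n-k)}$. This tends to zero, since $i+i'<k\le n-k$.

For $k=0$ there is no term $\omega'$, and we set $s=1$. ∎

### 2.6. Framed cycles

**Lemma 2.8.** *Let $0<k\le n/2$. Every nonzero class in $H_k(M;\mathbb Q)$ has a positive multiple represented by an immersed closed connected manifold with trivial normal bundle. If $k<n/2$ it can be taken embedded.*

*Proof.* Stable cohomotopy and cohomology agree rationally [Se]. By the Pontryagin construction, a multiple of the class is therefore represented by a closed framed submanifold $A\subset M\times\mathbb R^s$, for large $s$. We make it connected by framed connected sums.

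If $f:A\to M$ is the projection, then $TA\oplus\mathbb R^{n-k}$ and $f^*TM$ are stably isomorphic. They are isomorphic, since their rank exceeds $\dim A$. Hirsch's theorem [Hi] makes $f$ homotopic to an immersion with trivial normal bundle. The last claim follows by general position. ∎

A framing gives a tube $A\times\mathbb D^{n-k}$. Take a compactly supported form of top degree and integral one on the disk, pull it back to the tube, and push it forward to $M$. We call the result a *Thom form* $\tau_A$. Orientations are chosen so that $\int_M\gamma\wedge\tau_A=\int_A\gamma$ for closed $\gamma$.

## 3. Exchange of charge in a cap

### 3.1. About this section

In this section $n=2m$ with $m\ge2$, and all fields are defined on $V^m$. We construct fields whose relaxed energy is concentrated at finitely many transverse crossings, and show how to replace one collection of crossings by another. There are two operations, splitting and cancellation. In Section 3.4 we place infinitely many disjoint copies of one cap in $M$.

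### 3.2. Crossings and caps

Let $\mathbb D_r\subset\mathbb R^m$ be the open disk of radius $r$, and let $\mathbb B\subset\mathbb R^m\times\mathbb R^m$ be the closed ball of radius $5$. Fix a smooth form $\tau=f(|u|)\,du_1\wedge\dots\wedge du_m$ with $f\ge0$, compact support in $\mathbb D_1$, and integral one. For a closed round disk $E\subset\mathbb R^m$, let $\tau_E$ be the pull-back of $\tau$ by the translation and dilation taking $E$ onto $\overline{\mathbb D}_5$.

**Definition 3.1.** A *crossing* of a field $\omega$ is a closed ball, with a chart $(u,v)$ onto $\mathbb B$, in which
$$\omega=\lambda\otimes\tau(u)+\mu\otimes\tau(v),\qquad\lambda,\mu\in(V^m)^* .$$
We call $\lambda,\mu$ its *fluxes* and the region $\{|u|>1,\ |v|>1\}$ its *free part*. Its *sign* $\epsilon=\pm1$ records whether the chart preserves orientation.

The free part is connected, and the field vanishes there. Reflecting a coordinate or interchanging $u$ and $v$ replaces $(\lambda,\mu,\epsilon)$ by
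$$(-\lambda,\mu,-\epsilon),\qquad(\lambda,-\mu,-\epsilon),\qquad\text{or}\qquad(\mu,\lambda,(-1)^m\epsilon). \tag{3.1}$$
By Lemma 2.7, the relaxed energy of a crossing is at most $2|\lambda||\mu|$.

**Definition 3.2.** A *cap* is an oriented ball $O$ with a field $\omega$, formed by joining finitely many crossings in a chain by $1$-handles. The handles are attached in the free parts, and $\omega$ vanishes on them. The *charge* of the cap is
$$Q_O(x,y)=\int_O\omega x\wedge\omega y=\sum_{\text{crossings}}\epsilon\big(\lambda(x)\mu(y)+(-1)^m\mu(x)\lambda(y)\big). \tag{3.2}$$

### 3.3. The exchange theorem

**Theorem 3.3 (Exchange of charge).** *Let $(O,\omega)$ be a cap with rational fluxes. Let $(y_i)$ be a rational basis of $V^m$, with dual basis $(\ell_i)$. For every sufficiently divisible positive integer $D$ there is a $(V^m)^*$-valued form $\theta$, compactly supported in the interior of $O$, with the following properties.*

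1. *The field $\omega+d\theta$ is degenerate outside finitely many disjoint crossings, whose fluxes are of the form $(\ell_i/D,\ell_j/D)$ with $i\le j$.*
2. *For $i<j$ there are exactly $D^2|Q_O(y_i,y_j)|$ such crossings. For $i=j$ there are at most $\frac12D^2|Q_O(y_i,y_i)|+1$.*

*In particular, for every $J$,*
$$\int_Oe_J(\omega+d\theta)\le\sum_{i,j}|Q_O(y_i,y_j)|\,|\ell_i|\,|\ell_j|+\frac2{D^2}\sum_i|\ell_i|^2. \tag{3.3}$$

*Proof.* **Splitting.** Choose $D$ so that every flux is a sum of terms $\pm\ell_i/D$. In one crossing, write $\lambda=\sum_c\lambda_c$ and $\mu=\sum_{c'}\mu_{c'}$ in this way.

Choose disjoint closed round disks $E_c\subset\mathbb D_1$, and forms $\theta_c$ compactly supported in $\mathbb D_1$ with $d\theta_c=\tau_{E_c}-\tau$. Choose $E'_{c'}$ and $\theta'_{c'}$ similarly. Let $\chi$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Add to the field
$$\sum_c\lambda_c\otimes d\big(\chi(|v|)\theta_c(u)\big)+\sum_{c'}\mu_{c'}\otimes d\big(\chi(|u|)\theta'_{c'}(v)\big).$$

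Where $|v|>1$, the new field is pulled back by $(u,v)\mapsto(u,|v|)$. It is degenerate there, because $m+1<2m$. The same holds where $|u|>1$. On $\mathbb D_2\times\mathbb D_2$ it equals
$$\sum_c\lambda_c\otimes\tau_{E_c}(u)+\sum_{c'}\mu_{c'}\otimes\tau_{E'_{c'}}(v).$$
Thus it has one crossing in each box $E_c\times E'_{c'}$, with fluxes $(\lambda_c,\mu_{c'})$, and it is degenerate elsewhere.

The new field vanishes on the connected set $(\mathbb D_2\setminus\bigcup E_c)\times(\mathbb D_2\setminus\bigcup E'_{c'})$. This set meets the old free part. Each new free part is joined to it by increasing both radial coordinates in its box.

Perform this operation in every crossing. The sum (3.2) is unchanged. Any two new free parts can be joined by an arc which lies outside the new crossings and near which the field vanishes. Using (3.1), we arrange that all fluxes are $(\ell_i/D,\ell_j/D)$ with $i\le j$.

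**Cancellation.** Form as many disjoint pairs as possible of crossings with equal fluxes and opposite signs. Join the members of each pair by an arc as above, ending at boundary points with the same coordinate $o\in\partial\mathbb B$. Since $n\ge4$, the arcs can be taken embedded and disjoint.

A pair of crossings together with a thin handle along its arc forms a ball $C$. Let $\omega_0$ be the common model field on $\mathbb R^n$. Define a smooth map $F:C\to\mathbb R^n$ by the charts on the two crossings, sending the handle into a small convex neighbourhood of $o$ on which $\omega_0=0$. The field on $C$ is then $F^*\omega_0$.

The origin has two preimages under $F$, of opposite signs. Hence $F|_{\partial C}$ has degree zero as a map into
$$Y=\{|u|^2+|v|^2>4\}\simeq S^{n-1}.$$
By Hopf's theorem there is a smooth map $F':C\to Y$ equal to $F$ near $\partial C$. The field $\omega_0$ is degenerate on $Y$, so $F'^*\omega_0$ is degenerate on $C$. Replace the field on $C$ by $F'^*\omega_0$. The change is a closed form of degree $m<n$ with compact support in an open ball, so it has a compactly supported primitive.

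After all cancellations, the crossings with given fluxes have a common sign, and (3.2) determines their number. The exception is $i=j$ with $m$ odd. In that case (3.1) lets us choose the signs freely before pairing, so at most one crossing remains. This proves (1) and (2), and (3.3) follows from Lemma 2.7. ∎

### 3.4. Placing caps in the manifold

Assume $b_m>0$. By Lemma 2.8, choose framed immersed $m$-manifolds $A_s$ whose Thom classes form a rational basis of $V^m$. Let $(\lambda_s)$ be the dual basis.

Put the $A_s$ in general position and take thin tubes, with normal coordinate in $\mathbb D_1$. The tubes overlap only near the finitely many double points. There the two normal coordinates $(u,v)$ identify the overlap with $\mathbb D_1\times\mathbb D_1$. The tubes lie in the interior of a compact regular neighbourhood $W$ of a connected $m$-dimensional complex. Their exterior in $W$ is connected, because $m\ge2$.

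Choose disjoint closed round disks $E_1,E_2,\dots\subset\mathbb D_1\setminus\{0\}$, centred on a ray and converging to $0$. For a finitely supported real sequence $t=(t_p)$, let
$$\omega_t=\sum_s\sum_pt_p\,\lambda_s\otimes\tau_{s,p},$$
where $\tau_{s,p}$ is the Thom form of $A_s$ defined by $\tau_{E_p}$. This field is representing if $\sum t_p=1$.

**Lemma 3.4.** *There is a cap $O$ with rational fluxes and charge $Q|_{V^m}$, and there are disjoint oriented copies $O_{pq}\subset W$ of it, for $p,q\ge1$, with the following property. Every $\omega_t$ is degenerate outside these copies. On $O_{pq}$ it is obtained from the field of $O$ by replacing the fluxes $(\lambda,\mu)$ of each crossing by $(t_p\lambda,t_q\mu)$.*

*Proof.* At each double point, the box $E_p\times E_q$ contains a crossing with fluxes $(t_p\lambda_s,t_q\lambda_{s'})$, where $A_s$ and $A_{s'}$ are the sheets meeting there. Its sign is independent of $p$ and $q$. Away from these crossings, $\omega_t$ involves the differentials of at most one of the two normal coordinates, so it is degenerate.

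Let $O$ have one crossing for each double point, with fluxes $(\lambda_s,\lambda_{s'})$ and the corresponding sign. Taking $t=(1,0,\dots)$ shows that its charge is $Q|_{V^m}$.

It remains to embed the handles. Put $K=\{0\}\cup\bigcup E_p$. In each overlap, all the fields $\omega_t$ vanish on the connected open set $(\mathbb D_1\setminus K)^2$. This set gives access both to the exterior of the tubes and to the free part in every box. Thus the crossings with indices $(p,q)$ can be joined by arcs avoiding all other boxes and the supports of all $\omega_t$.

Enumerate the pairs $(p,q)$ and choose the arcs successively, avoiding the finitely many earlier handles by general position. Since the orientations agree, the given embeddings of the crossings extend over thin handles along these arcs. ∎

**Remark 3.5.** Take $t=(1,0,\dots)$ and evaluate $\omega_t$ at a rational class. We obtain a representative which is degenerate outside finitely many crossings with rational scalar fluxes. The free parts are joined through an open set where the form vanishes. This remains true in any connected covering space, since the exterior of the lifted tubes is still connected.

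## 4. The period mapping

### 4.1. Assumptions throughout this section

We return to arbitrary $n\ge3$. Call a homogeneous $J$-orthonormal basis of $V$ *adapted* if $J$ permutes it up to sign. A homogeneous unit vector $x$ with $x\perp Jx$ belongs to an adapted basis, and it defines an element
$$S_x=x\otimes x^\flat-Jx\otimes(Jx)^\flat\in\mathfrak p_J .$$
These elements span $\mathfrak p_J$. Indeed, if $S\in\mathfrak p_J$ and $Sx=sx$, then $SJx=-sJx$, and the spectral theorem applies. Since $S_{Jx}=-S_x$, vectors of degree at most $n/2$ suffice.

Fix $J_0\in\mathcal P$. Choose vectors $x$ of this kind, of degree at most $n/2$, for which the $S_x$ form a basis of $\mathfrak p_{J_0}$. Call them *test vectors*. Choose adapted bases $(x_i^\nu)_i$, $\nu=1,\dots,r$, such that each test vector belongs to one of them.

Transport these data to $J=J_0e^S$ by $e^{-S/2}$. We obtain adapted bases $x_i^\nu(J)$ and test vectors for every $J$, depending smoothly on $J$.

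Constants denoted by $C$, or implied by $O(\cdot)$, depend only on these fixed data. In particular, they do not depend on $J$ or on any metric.

### 4.2. Fields adapted to a polarization

**Proposition 4.1.** *For every $\eta>0$ there are representing fields $\omega_J$, continuous in $J\in\mathcal P$ in the uniform topology, such that:*

1. $\int_Me_J(\omega_J)<b+\eta^2$.
2. *For each test vector $x$ of $J$ there is a Borel set $U_x$ on which $\omega_J$ is split in the degree of $x$. In the notation of (2.3),*
$$|\lambda-x^\flat|\le\eta,\qquad|\mu-(Jx)^\flat|\le\eta,\qquad\int_{U_x}|\alpha\wedge\beta|\ge\frac1{3r}.$$

*Proof.* Let $\delta>0$ be small. Choose a locally finite cover of $\mathcal P$ by relatively compact open sets $\mathcal U_\kappa$, $\kappa\geq 1$, and homogeneous rational bases $(y_i^{\kappa\nu})_i$, such that
$$|y_i^{\kappa\nu}-x_i^\nu(J)|_J<\delta\qquad(J\in\mathcal U_\kappa).$$
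The dual bases satisfy $|\ell_i^{\kappa\nu}-x_i^\nu(J)^\flat|_J\le C\delta$. Let $(\phi_\kappa)$ be a subordinate partition of unity. We define $\omega_J$ in three ranges of degrees.

**The middle degree.** This step is omitted unless $n=2m$ and $b_m>0$. Apply Theorem 3.3 to the cap $O$ of Lemma 3.4 and the middle-degree part of each basis $(y_i^{\kappa\nu})$. This gives forms $\theta^{\kappa\nu}$ on $O$.

The matrix of $Q$ in an adapted basis is a signed permutation matrix. Therefore, by (3.3) with $D$ large, the modified field on $O$ has relaxed energy at most $b_m+C\delta$ for $J\in\mathcal U_\kappa$. Let $\theta^\kappa_{pq}$ be the copy of $\theta^{\kappa\nu}$ on $O_{pq}$, where $\nu\equiv q\pmod r$.

Let $N=N(J)\ge2$ be a continuous real-valued function, to be chosen. Put
$$t_p=\min\big(1,\max(0,N-p+1)\big),\qquad\text{so that }\sum_pt_p=N .$$
Divide $[0,N-1]$ into consecutive intervals $I_\kappa$ of lengths $(N-1)\phi_\kappa(J)$, and put
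$$w^\kappa_{pq}=t_{q+1}\,\big|I_\kappa\cap[p-1,p]\big| .$$
If $w^\kappa_{pq}\ne0$, then $t_p=t_q=1$ and $J\in\mathcal U_\kappa$. Define
$$\omega_J|_{V^m}=\frac1N\Big(\omega_t+\sum_{\kappa,p,q}w^\kappa_{pq}\,d\theta^\kappa_{pq}\Big).$$
The sum is locally finite in $J$. Hence this is a continuous family of representing fields, supported in $W$.

Call $O_{pq}$ *pure* if some $w^\kappa_{pq}$ equals one. There are at most $N^2$ pure caps, each of relaxed energy at most $N^{-2}(b_m+C\delta)$.

Only caps with $p,q<N+1$ have nonzero relaxed energy. At most $(d+4)(N+1)$ of these are impure, where $d$ is the number of indices with $\phi_\kappa(J)>0$. On an impure cap, $N\omega_J|_{V^m}$ belongs to a compact family of fields on the fixed model $O$. This family is independent of $p,q,N$ and can be chosen locally uniformly in $J$.

Thus the impure caps contribute at most $K(J)/N$, for a locally bounded function $K$. Choose $N(J)$ so large that $K(J)/N\le\delta$, and that each residue class of $q$ modulo $r$ accounts for at least $N^2/(2r)$ pure caps. The total relaxed energy in the middle degree is then at most $b_m+C\delta$.

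**Degrees above the middle.** For each $x_i^\nu$ of degree $k<n/2$ and each $\kappa$, Lemma 2.8 gives a connected framed submanifold $B=B_i^{\kappa\nu}$ and a number $c=c_i^{\kappa\nu}\ne0$ with
$$\ell_i^{\kappa\nu}=c\int_B .$$
If $k=0$, we take $B$ to be a point. Choose these submanifolds successively. By general position, their closed tubes can be made disjoint from one another and from $W$.

Take Thom forms $\tau_B$, defined by nonnegative bump functions and supported in smaller tubes. Set $\mu_i^{\kappa\nu}=Q(y_i^{\kappa\nu},\cdot)$. For fixed $\kappa,\nu$ and $k$, these functionals form the basis dual to the classes $c_i^{\kappa\nu}[\tau_{B_i^{\kappa\nu}}]$ of $V^{n-k}$. Hence
$$\omega_J|_{V^{n-k}}=\sum_{\kappa,\nu}\frac{\phi_\kappa(J)}r\sum_{i:\ \deg x_i^\nu=k}\mu_i^{\kappa\nu}\otimes c_i^{\kappa\nu}\tau_{B_i^{\kappa\nu}}$$
is representing. Moreover, $|\mu_i^{\kappa\nu}-(Jx_i^\nu(J))^\flat|_J<\delta$ on $\mathcal U_\kappa$.

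**Degrees below the middle.** Start with any representing field in these degrees. The tube of $B=B_i^{\kappa\nu}$ retracts onto a connected oriented $k$-manifold. By adding an exact field supported in this tube, we can therefore arrange the following on the smaller tube:

- the field vanishes in the degrees $j$ with $k<j<n/2$;
- in degree $k$ it equals $\ell_i^{\kappa\nu}\otimes\alpha_B$, where $\alpha_B$ is pulled back from a nowhere vanishing $k$-form on $B$ of integral $1/c$.

For $k=0$ the second condition holds automatically. Multiply the correction by a continuous function of $J$ which is supported in $\mathcal U_\kappa$ and equals one on the support of $\phi_\kappa$. The corrections are locally finite in $J$, and adding all of them completes the definition of $\omega_J$.

**Verification.** If $\phi_\kappa(J)>0$, then on the smaller tube of $B_i^{\kappa\nu}$ the field is split, with
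$$\lambda=\ell_i^{\kappa\nu},\qquad\mu=\mu_i^{\kappa\nu},\qquad\int|\alpha\wedge\beta|=\phi_\kappa(J)/r .$$
By Lemma 2.7(3), these tubes contribute at most $2\sum_{k<n/2}b_k+C\delta$ to the relaxed energy. Outside them only the middle degree contributes, by Lemma 2.7(2). The total is at most $b+C\delta$, which gives (1) for small $\delta$.

For a test vector $x=x_i^\nu(J)$ of degree less than $n/2$, let $U_x$ be the union of these tubes over $\kappa$. The integral in (2) is $1/r$.

For a test vector of degree $n/2$, we have $Jx=\pm x_j^\nu(J)$ with $j\ne i$. Let $U_x$ be the union of the crossings with indices $\{i,j\}$ in the pure caps with $q\equiv\nu$. There the field is split with $\lambda=\ell_i^{\kappa\nu}$ and $\mu=\pm\ell_j^{\kappa\nu}$. By Theorem 3.3(2), each of these caps contributes
$$N^{-2}|Q(y_i^{\kappa\nu},y_j^{\kappa\nu})|\ge\tfrac23N^{-2}$$
to the integral. This proves (2) for small $\delta$. ∎

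### 4.3. A right inverse of the period mapping

**Theorem 4.2.** *Let $M$ be a closed, connected, oriented smooth manifold of dimension at least three. There is a family of Riemannian metrics $(\hat g_J)_{J\in\mathcal P}$, smooth on $\mathcal P\times M$, such that*
$$\Pi(\hat g_J)=J\qquad\text{for all }J\in\mathcal P .$$

*Proof.* Take the fields of Proposition 4.1, with $\eta\le1/4$ to be chosen.

**Approximate solutions.** By Lemma 2.5, for each $J$ there is a metric in which $\|\omega_J\|^2<b+\eta^2$. The same metric works for all nearby $J$. Patch these local choices by taking pointwise centres of mass, weighted by a smooth partition of unity on $\mathcal P$. By the convexity noted in Section 2.4, we obtain a smooth family $g_J$ satisfying the same inequality. Proposition 2.3 gives
$$|S_J(g_J)|+\|\omega_J-h_{g_J}\|+\|*\omega_J-\omega_JJ\|\le C\eta. \tag{4.1}$$

**The derivative.** Fix $J$ and a test vector $x$ of degree $k$, and write $\omega=\omega_J$ and $h=h_{g_J}$. On $U_x$, in the notation of (2.3), put
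$$\omega^1=x^\flat\otimes\alpha+(Jx)^\flat\otimes\beta+\omega',\qquad\omega^0=x^\flat\otimes\alpha+(Jx)^\flat\otimes*\alpha .$$
Since $x\perp Jx$, we have $|\omega-\omega^1|\le2\eta|\omega^1|\le4\eta|\omega|$.

The map $*\omega^1-\omega^1J$ sends $x$ to $*\alpha-\beta$. It sends each $y$ of degree less than $k$ to $*\omega'y$. Hence $|\omega^1-\omega^0|\le|*\omega^1-\omega^1J|$. Together with (4.1), this yields
$$\|h-\omega^0\|_{L^2(U_x)}+\|\beta-*\alpha\|_{L^2(U_x)}\le C\eta. \tag{4.2}$$
In particular, for small $\eta$, the number $w=\|\alpha\|^2_{L^2(U_x)}$ satisfies $1/(4r)\le w\le C$.

At points of $U_x$ where $\alpha\ne0$, let $A$ be $2/(n-k)$ times the orthogonal projection onto the $(n-k)$-dimensional kernel of $\alpha$. Put $A=0$ elsewhere. Then $\hat A\alpha=\alpha$ and $\hat A(*\alpha)=-*\alpha$. By (4.2),
$$(\hat Ahy,hy)=w\langle S_xy,y\rangle_J+O(\eta)|y|_J^2\qquad(y\in V).$$
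Divide $A$ by $w$ and approximate it boundedly almost everywhere by smooth symmetric endomorphisms. We obtain a smooth $A_x$ such that
$$\|A_x\|_\infty<C,\qquad\big|(\hat A_xhy,hy)-\langle S_xy,y\rangle_J\big|<C\eta\quad\text{for }|y|_J=1. \tag{4.3}$$
As conditions on the symmetric tensor $g_J(A_x\cdot,\cdot)$, these are convex, and they persist for nearby $J$. By a partition of unity, we may therefore choose $A_x=A_x(J)$ smoothly in $J$.

**Exact solutions.** For a real vector $\xi=(\xi_x)$ indexed by the test vectors, let
$$g_{J,\xi}=(g_J)_{\sum\xi_xA_x(J)},$$
and let $F_J(\xi)$ be the coordinate vector of $S_J(g_{J,\xi})$ in the basis $(S_x)$. By (2.1), (4.1), (4.3) and Lemma 2.4,
$$|F_J(0)|\le C\eta,\qquad|dF_J(0)-I|\le C\eta,\qquad|d^2F_J(\xi)|\le C\quad(|\xi|\le\rho_0).$$
Here $C$ and $\rho_0>0$ are independent of $J$ and of all small $\eta$.

Choose first $\rho\le\rho_0$ and then $\eta$ sufficiently small. For every $J$, the map $\xi\mapsto\xi-F_J(\xi)$ then has derivative of norm at most $1/2$ on the closed ball of radius $\rho$, and maps this ball into its interior. Its unique fixed point $\xi(J)$ is smooth in $J$, by the implicit function theorem. The metric $\hat g_J=g_{J,\xi(J)}$ satisfies $S_J(\hat g_J)=0$, as required. ∎

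### 4.4. Self-dual forms and intermediate Jacobians

A polarization consists of an arbitrary inner product on each $V^k$ with $k<n/2$, together with its part in the middle degree. We record what Theorem 4.2 says about the latter.

**Corollary 4.3.** *Suppose that $n$ is divisible by four. Every maximal positive subspace $H$ of the intersection form on $H^{n/2}(M;\mathbb R)$ is the space of self-dual harmonic forms of a metric. The metric can be chosen to depend smoothly on $H$.*

*Proof.* Take $J=1$ on $H$ and $J=-1$ on its $Q$-orthogonal complement, and fix $J$ in the other degrees. ∎

For $n=2m$ with $m$ odd, the Lazzeri Jacobian is the quotient of $V^m$ by its integer lattice, with complex structure given by the Hodge star and principal polarization given by $Q$.

**Corollary 4.4.** *If $m\ge3$ is odd, every principally polarized abelian variety of dimension $b_m/2$ is the Lazzeri Jacobian of a metric on $M$.*

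*Proof.* All unimodular symplectic lattices of rank $b_m$ are isomorphic, and a compatible complex structure is the middle-degree part of a polarization. ∎

**Remark 4.5.** The hypothesis $n\ge3$ is necessary. A product of two or more elliptic curves, with the product polarization, is not the Jacobian of a compact Riemann surface.

## 5. The optimal stable systolic inequality

Assume that $n=2m\ge4$ and $b_m=1$, so that $m$ is even. Denote the pointwise comass of an $m$-form by $|\cdot|^*$. This is its largest value on an orthonormal $m$-frame. Define the Wirtinger constant
$$W_m=\max\{|\varphi\wedge\varphi|:\ \varphi\in\Lambda^m(\mathbb R^{2m})^*,\ |\varphi|^*=1\}.$$
One has $W_4=14$, attained by the Cayley form [BKSW].

Let $x$ generate the integer lattice in $V^m$, and orient $M$ so that $Q(x,x)=1$. The stable systole $\operatorname{stsys}_m(g)$ is the stable norm of a generator of $H_m(M;\mathbb Z)$ modulo torsion. By the duality of mass and comass [Fe],
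$$\operatorname{stsys}_m(g)^{-1}=\inf_{[\omega]=x}\ \sup_M|\omega|_g^*. \tag{5.1}$$

**Theorem 5.1.** *Under these assumptions,*
$$\sup_g\frac{\operatorname{stsys}_m(g)^2}{\operatorname{vol}(M,g)}=W_m .$$
*In particular, the supremum equals $14$ for $\mathbb{HP}^2$.*

*Proof.* The known upper bound follows from (5.1) and $\int_M\omega\wedge\omega=1$.

For the lower bound, let $c(\omega)$ be the pointwise infimum of $(|\omega|_g^*)^2\mathrm{vol}_g$. It is at most the relaxed energy of $\omega$. Given a metric $g$ and a smooth function $f>|\omega|_g^*$, the metric $f^{2/m}g$ has volume $\int f^2\,\mathrm{vol}_g$ and stable systole at least one. By Lemma 2.5, it therefore suffices to show that
$$\inf_{[\omega]=x}\int_Mc(\omega)\le1/W_m. \tag{5.2}$$

Let $\varphi$ be a constant form with rational coefficients such that $\varphi\wedge\varphi$ is $a>0$ times the Euclidean volume form. Apply Remark 3.5 to its class on $\mathbb R^n/\mathbb Z^n$. We obtain a periodic form $\varphi'=\varphi-d\theta$ on $\mathbb R^n$, with $\theta$ periodic. It is degenerate outside a periodic family of crossings with rational fluxes, whose charge per period cell is $a$.

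Let $B_R$ be the Euclidean ball of radius $R$, and let $v_R$ be its volume. Put $\psi=\varphi'+d(\chi\theta)$, where $\chi=1$ on $B_{R-2}$, $\chi=0$ outside $B_{R-1}$, and $\chi$ and $d\chi$ are bounded independently of $R$.

Project the $n$-sphere of radius $R$ orthogonally onto $\overline B_R$. Pull back $\psi$ to the hemisphere where the projection preserves orientation, and pull back $\varphi'$ to the other hemisphere. This defines a smooth closed form $\sigma$ on the sphere.

In the second hemisphere, select the crossings belonging to period cells contained in $B_{R-R_0}$. By Remark 3.5 and periodicity, $R_0$ can be fixed independently of $R$ so that their free parts are joined through an open set where $\sigma=0$. Their total charge is $-av_R+O(R^{n-1})$. Outside these crossings,
$$\int c(\sigma)\le(|\varphi|^*)^2v_R+O(R^{n-1}).$$

Now represent $x$ on $M$ as in Remark 3.5. Choose rational numbers $t=t(R)$ with $t^2av_R\to1$. Insert $t\sigma$ into $M$ by a connected sum with the sphere, performed in the open sets which join the free parts. Neither the manifold nor the cohomology class changes.

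Join the crossings of $M$ and the selected crossings into one cap. Its fluxes are rational, and its charge is
$$1-t^2\big(av_R+O(R^{n-1})\big)\longrightarrow0 .$$
By (3.3), an exact modification inside the cap makes its relaxed energy tend to zero. The resulting representatives of $x$ satisfy
$$\limsup_{R\to\infty}\int_Mc(\omega)\le(|\varphi|^*)^2/a .$$
Rational forms are dense, so the right side can be made arbitrarily close to $1/W_m$. This proves (5.2). ∎

## References

[Ba] I. Babenko, *Asymptotic invariants of smooth manifolds*, Russian Acad. Sci. Izv. Math. 41 (1993).

[BKSW] V. Bangert, M. Katz, S. Shnider and S. Weinberger, *$E_7$, Wirtinger inequalities, Cayley 4-form, and homotopy*, Duke Math. J. 146 (2009).

[CS] M. Camar-Eddine and P. Seppecher, *Closure of the set of diffusion functionals with respect to the Mosco-convergence*, Math. Models Methods Appl. Sci. 12 (2002).

[CdV] Y. Colin de Verdière, *Construction de laplaciens dont une partie finie du spectre est donnée*, Ann. Sci. École Norm. Sup. 20 (1987).

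[DK] S. Donaldson and P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[Fe] H. Federer, *Real flat chains, cochains and variational problems*, Indiana Univ. Math. J. 24 (1974).

[Gr] M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999.

[Hi] M. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959).

[Ka] M. Katz, *Four-manifold systoles and surjectivity of period map*, Comment. Math. Helv. 78 (2003).

[Kr] H. Karcher, *Riemannian center of mass and mollifier smoothing*, Comm. Pure Appl. Math. 30 (1977).

[Ru] E. Rubei, *Lazzeri's Jacobian of oriented compact Riemannian manifolds*, Ark. Mat. 38 (2000).

[Sc] C. Scaduto, *Metric stretching and the period map for smooth 4-manifolds*, arXiv preprint, 2023.

[SS] E. Schippers and W. Staubach, *Scattering theory on Riemann surfaces II: the scattering matrix and generalized period mappings*, arXiv preprint, 2025.

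[Se] J.-P. Serre, *Groupes d'homotopie et classes de groupes abéliens*, Ann. of Math. 58 (1953).
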